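\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FLe}{\mathbf{FL_e}}
\newcommand{\CFL}{\mathbf{CFL_e}}
\newcommand{\LL}{\mathbf{LL}}
\newcommand{\ILL}{\mathbf{ILL}}
\newcommand{\LLW}{\mathbf{LLW}}
\newcommand{\LLC}{\mathbf{LLC}}
\newcommand{\LK}{\mathbf{LK}}
\newcommand{\LJ}{\mathbf{LJ}}
\newcommand{\RM}{\mathsf{RM}_3}
\newcommand{\Lu}{\mathcal{L}_u}
\newcommand{\T}{\mathsf{T}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
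\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hit}{\mathit{Hit}}
\newcommand{\Bad}{\mathit{Bad}}
\newcommand{\bigast}{\mathop{\mbox{\Large$\ast$}}}

\begin{document}

\title{Optimal Separations Between Linear Logics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Akbar Tabatabai and Jalali found $\FLe$-provable formulas that have short proofs in $\LK$ and need proofs of size $2^{n^{\Omega(1)}}$ in affine linear logic. We show that one new theorem can take the place of $\LK$, and that the gap can be made as large as possible.

Let $G$ be classical or intuitionistic linear logic extended by any structural rules with a shared context, the only exception being classical logic itself. Let $\alpha$ be any formula in the language of $\FLe$ that $G$ does not prove. We construct $\FLe$-provable formulas of size $O(n)$ that follow from $\alpha$ by one inference, while their $G$-proofs have $2^{\Omega(n)}$ lines. We obtain a gap of the same order for the cut rule. These bounds are optimal up to the constant in the exponent. It follows that, on $\FLe$-provable formulas, none of contraction, weakening and cut is simulated by the other two. This settles all the comparisons between these rules that Akbar Tabatabai and Jalali left open.
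\end{abstract}

\section{Introduction}

A basic aim of proof complexity is to find out which rules of inference make proofs shorter \cite{CR}. For the classical sequent calculus $\LK$, no superpolynomial lower bound is known. More is known for non-classical logics. Hrube\v{s} \cite{Hrubes} proved an exponential lower bound for intuitionistic logic, Je\v{r}\'abek \cite{Jer09} extended it to logics of unbounded branching, and Jalali \cite{Jalali} transferred it to intuitionistic substructural logics.

Akbar Tabatabai and Jalali \cite{AJ} then treated logics with an involutive negation. Their main theorem gives formulas, provable in the weak calculus $\FLe$, that have polynomial-size $\LK$-proofs and need size $2^{n^{\Omega(1)}}$ in affine linear logic $\LLW$. Their short proofs use the whole of $\LK$. They ask whether contraction alone, or weakening alone, already gives a speed-up. They also ask how the cut-free calculi compare, and whether their bound holds for the number of lines.

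The closest later work is by Akbar Tabatabai \cite{AT}. He shows that an \emph{intuitionistic} structural calculus is exponentially separated from every logic not contained in it, by joining a hard formula to an unprovable one with a disjunction. We use formulas of the same shape. His notion of a single-conclusion structural rule is wider than ours, but his theorem does not apply to classical calculi, and its hardness comes from the earlier bounds of the form $2^{n^{\Omega(1)}}$.

\subsection{Our Contribution}

We consider \emph{structural calculi}: extensions of classical linear logic $\LL$ or intuitionistic linear logic $\ILL$ by rules such as weakening, contraction, mingle and the knotted rules (Definition~\ref{def:structural}). Such a calculus is \emph{proper} unless it is classical and derives both weakening and contraction. Let $\Lu$ be the language of $\FLe$.

\begin{theorem}\label{thm:main}
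There are a constant $c>0$ and polynomial-time constructible $\FLe$-provable formulas $\Phi_n$ of size $O(n)$ such that the following holds for all large $n$. Let $G$ be a proper structural calculus, and let $\alpha$ be an $\Lu$-formula that is not provable in $G$ and shares no atom with $\Phi_n$. Then every $G$-proof of $\alpha\vee\Phi_n$ has at least $2^{cn}$ lines.
\end{theorem}

The formula $\alpha\vee\Phi_n$ is provable in $\FLe$. For fixed $\alpha$, it has a proof of size $O(n)$ in every extension of $\FLe$ that proves $\alpha$. Thus every new theorem yields an exponential speed-up on the old ones. The bound is optimal, because an $\FLe$-provable formula of size $m$ has a cut-free $\FLe$-proof of size $2^{O(m)}$. Removing the word ``proper'' would require an exponential lower bound for $\LK$.

\subsubsection{Contraction-free Calculi}
For $\alpha=p\to p*p$, the theorem strengthens the main result of \cite{AJ} in three ways. The short proof is intuitionistic, has no cut and no weakening, and uses one contraction, on an atom. The lower bound for $\LLW$ counts lines, so it also holds for extended Frege systems. Finally, the exponent is linear in the size of the formula.

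\subsubsection{Weakening-free Calculi}
For $\alpha=p\to1$, one weakening gives the same speed-up over $\LLC$, that is, linear logic with contraction. The separation of $\LLC$ from $\LK$ noted in \cite{AJ} comes from the complexity of the decision problem, and it cannot be witnessed in that way by $\FLe$-provable formulas.

\subsubsection{Cut-free Calculi}
We also make the separation for cut in \cite{AJ} optimal (Theorem~\ref{thm:cut}). Following \cite{AJ}, write $G\leq_{\FLe}H$ if every $G$-proof of an $\FLe$-provable sequent can be replaced by an $H$-proof that is at most polynomially larger. If $G$ is a cut-free linear calculus and $X,Y\subseteq\{c,w,cut\}$, we obtain
\[
GX\leq_{\FLe}GY\quad\text{if and only if}\quad X\subseteq Y .
\]
This fills in the four open entries of \cite[Table 1]{AJ} and all the cut-free comparisons. Table~\ref{tab:results} lists the witnesses.

\begin{table}[ht]
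\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
Principle & Formula of size $O(n)$ & Short proofs in & $2^{\Omega(n)}$ lines in\\
\hline
contraction & $(p\to p*p)\vee\Phi_n$ & cut-free $\mathbf{FL_{ec}}$ & $\LLW$\\
weakening & $(p\to 1)\vee\Phi_n$ & cut-free $\mathbf{FL_{ew}}$ & $\LLC$\\
involution & $(\neg\neg p\to p)\vee\Phi_n$ & cut-free $\CFL$ & $\LJ_!$\\
cut & $\Psi_n$ & $\FLe$ & cut-free $\LK_!$\\
\hline
\end{tabular}
\caption{Four optimal separations. All the formulas are provable in $\FLe$.}\label{tab:results}
\end{table}

\subsection{Methods}

\subsubsection{Pruning and Slashing}
The argument of \cite{AT} rests on the feasible disjunction property. Classical calculi with contraction prove $p\vee\neg p$, so they have no disjunction property at all. We work around this by reading the lines of a proof as Horn rules, and deleting from the proof everything that these rules do not reach. What remains is again a proof. Unless the Horn rules solve a hard computational problem, it is a proof of $\alpha$. This \emph{pruning} is the main new proof-theoretic step, and it works for any structural rules.

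For classical calculi with weakening we use a version of Kleene's slash. Its feasible forms go back to \cite{FFF,Jer09,Jer23}, and our two-sided variant resembles Slaney's metavaluations \cite{Slaney}.

\subsubsection{Monotone Circuits and Parity Checks}
Both arguments extract a monotone circuit from a proof, as in \cite{Hrubes}. For an optimal gap we need a problem with linear-size descriptions and monotone complexity $2^{\Omega(n)}$. The bounds for $N$ variables in \cite{HR,CKR,She} go up to $2^{\Omega(\sqrt N)}$, which is not enough, so we prove the bound we need in Section~\ref{sec:details}. The proof follows Razborov's method of approximations \cite{Raz}. It uses bounded independence, as Harnik and Raz do \cite{HR}, and it is applied to a linear span problem, as in \cite{She}. Sunflowers are replaced by hypercontractivity.

\section{Preliminaries}

The language $\Lu$ is $\{0,1,\wedge,\vee,*,\to\}$, and the full language also has $\top$, $\bot$ and $!$. Here $*$ is the multiplicative conjunction, $\wedge$ and $\vee$ are additive, and $\neg A$ is $A\to0$. For an atom $x$ we put $\hat x:=x\wedge1$. Proofs are dag-like. Size is the number of symbols, with each atom counted as one symbol. As in \cite{AJ}, the \emph{number of lines} $l(\pi)$ is the number of formula occurrences that are members of sequents of $\pi$.

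\subsection{Sequent Calculi}

We identify a sequent with a multiset of \emph{signed formulas}. A formula $A$ of the antecedent is written $\T A$, and a formula $A$ of the succedent is written $\F A$. The \emph{complement} $\bar s$ of $s$ has the opposite sign. Products, sums and their \emph{components} are as follows.
\begin{center}
\begin{tabular}{|l|l||l|l|}
\hline
Product & Components & Sum & Components\\
\hline
$\T(A*B)$ & $\T A,\ \T B$ & $\T(A\vee B)$ & $\T A,\ \T B$\\
$\F(A\to B)$ & $\T A,\ \F B$ & $\F(A\wedge B)$ & $\F A,\ \F B$\\
$\T1,\ \F0$ & none & $\T\bot,\ \F\top$ & none\\
\hline
\end{tabular}
\end{center}
Their complements are the \emph{dual products} and \emph{dual sums}, with complemented components. Write $s_1,\dots,s_m$ for the components of $s$, so that $m\in\{0,2\}$. The calculus $\LL$ of \cite{AJ} has the identity axioms $s,\bar s$, the cut rule from $\Gamma,s$ and $\Delta,\bar s$ to $\Gamma,\Delta$, and the rules
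\[
\frac{\Gamma,s_1,\dots,s_m}{\Gamma,s}\ (\text{product})\qquad
\frac{\Gamma_1,s_1\quad\cdots\quad\Gamma_m,s_m}{\Gamma_1,\dots,\Gamma_m,s}\ (\text{dual product})
\]
\[
\frac{\Gamma,s_1\quad\cdots\quad\Gamma,s_m}{\Gamma,s}\ (\text{sum})\qquad
\frac{\Gamma,s_i}{\Gamma,s}\ (\text{dual sum})
\]
\[
\frac{\Gamma,\T A}{\Gamma,\T{!A}}\,(L!)\qquad
\frac{\Gamma}{\Gamma,\T{!A}}\,(W!)\qquad
\frac{\Gamma,\T{!A},\T{!A}}{\Gamma,\T{!A}}\,(C!)\qquad
\frac{\Gamma,\F A}{\Gamma,\F{!A}}\,(R!).
\]
In $(R!)$, every member of $\Gamma$ has the form $\T{!B}$. A calculus \emph{proves} $A$ if it proves the sequent $\F A$. The $!$-free fragment of $\LL$ is $\mathbf{MALL}$, and its $\Lu$-fragment is $\CFL$. Allowing at most one $\F$-formula in each sequent gives $\ILL$, $\mathbf{IMALL}$ and $\FLe$, respectively.

\begin{definition}\label{def:structural}
A \emph{structural rule} is given by a matrix $(e_{ji})$ of natural numbers with $r\geq1$ rows and $k\geq1$ columns. Its instances are
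\[
\frac{\Gamma,\ e_{j1}\Sigma_1,\ \dots,\ e_{jk}\Sigma_k\qquad(1\leq j\leq r)}{\Gamma,\Sigma_1,\dots,\Sigma_k},
\]
where $e\Sigma$ denotes $e$ copies of the multiset $\Sigma$. A \emph{classical structural calculus} is $\LL$ with any set of structural rules. An \emph{intuitionistic} one is $\ILL$ with any set of structural rules, applied to multisets $\Sigma_i$ of $\T$-formulas, and possibly with right weakening.
\end{definition}

These are the simple rules of \cite{GJ}. Weakening is the matrix $(0)$, contraction is $(2)$, and mingle is the $2\times2$ identity matrix. The knotted axiom $p^k\to p^m$, for $k\geq1$, corresponds to the matrix whose rows are all vectors in $\mathbb N^k$ with sum $m$. Adding weakening, contraction or both to $\LL$ gives $\LLW$, $\LLC$ and $\LK_!$. Adding both to $\ILL$ gives $\LJ_!$.

Every structural calculus is closed under substitution. It is also sound for truth tables, when $*$ is read as $\wedge$, $1$ as true, $0$ as false, and $!$ is ignored.

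Call a classical structural calculus \emph{relevant} if none of its matrices has a zero column. Call it \emph{affine} if every column of each of its matrices has an entry that is at most $1$. For example, $\LLC$ is relevant, $\LLW$ is affine, and $\LL$ is both.

\begin{lemma}\label{lem:cases}
A proper structural calculus is intuitionistic, relevant or affine.
\end{lemma}
\begin{proof}
Suppose $G$ is classical, but neither relevant nor affine. Take a zero column, and let the $\Sigma_i$ of the other columns be empty. This gives weakening. Do the same with a column whose entries are all at least $2$. Each premise then follows from $\Gamma,\Sigma,\Sigma$ by weakening, so contraction is derivable too.
\end{proof}

\subsection{A Three-valued Model}

The Sugihara algebra $\RM$ is the chain $\vf<\vm<\vt$, with $\wedge$ and $\vee$ as minimum and maximum, $\bot=\vf$, $0=1=\vm$ and $\top=\vt$. Negation exchanges $\vf$ and $\vt$. The product $x*y$ is $\vf$ if an argument is $\vf$, and is $\max(x,y)$ otherwise. Finally, $x\to y=\neg(x*\neg y)$ and $!x=\min(x,\vm)$.

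Under a valuation, $\T A$ has the value of $A$, and $\F A$ has the value of $\neg A$. A signed formula is \emph{designated} if its value is not $\vf$. A sequent is \emph{valid} if some member has value $\vf$ or all members have value $\vm$.

\begin{lemma}\label{lem:rm}
Every sequent provable in a relevant calculus is valid under every valuation in $\RM$.
\end{lemma}
\begin{proof}
The algebra $\RM$ is a bounded involutive commutative residuated lattice, and a sequent is valid exactly when the product of its values is at most $\vm$. So the rules of $\mathbf{MALL}$ are sound \cite{GJKO}. The rules $(L!)$, $(W!)$ and $(C!)$ are sound because $!x\leq x$, $!x\leq\vm$ and $*$ is idempotent. In $(R!)$, if no member of $\Gamma$ has value $\vf$, then all have value $\vm$. Validity of the premise then forces $A\geq\vm$, so $!A=\vm$.

Suppose the conclusion of a structural rule is invalid. It has a member of value $\vt$ and none of value $\vf$. As no column is zero, that member occurs in some premise, which is then invalid.
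\end{proof}

\section{Parity-Check Formulas}\label{sec:formulas}

We first describe two set families that are hard to separate, and then express in $\FLe$ that they intersect. Monotone circuits have constants and binary gates $\wedge,\vee$. We view their inputs as sets.

A random subset of $[N]$ is \emph{$\eta$-biased} if it contains each element independently with probability $\eta$. It is \emph{$k$-wise uniform} if any $k$ of its membership bits are independent and unbiased.

\begin{theorem}\label{thm:circuit}
There are constants $\eta>0$ and $m$ with the following property. Let $X\subseteq[N]$ be $k$-wise uniform, where $36\leq k\leq N$, and let $Z\subseteq[N]$ be $\eta$-biased. Suppose a monotone circuit always accepts $X$, and rejects $[N]\setminus Z$ with probability at least $1/2$. Then it has at least $3^{\lfloor k/18\rfloor}/8-mN$ gates.
\end{theorem}

The proof is in Section~\ref{sec:details}. Fix this $\eta$. We use the following standard fact on low-density parity-check codes; see \cite{Gallager} for existence and \cite{SS,CRVW} for explicit constructions. There is $\kappa>0$ such that, for all large $n$, one can construct in polynomial time an $r\times n$ matrix $M$ over $\Ft$ with $1\leq r\leq\eta n/2$ and $O(n)$ nonzero entries, in which any set of at most $\kappa n$ columns is linearly independent.

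Let $I=[n]\cup([r]\times\Ft)$. For $t\in\Ft^r$, put $t^{+}=\{(j,t_j):j\in[r]\}$, and let $t^-=([r]\times\Ft)\setminus t^+$. Define two families of subsets of $I$:
\begin{align*}
\cX_n&=\{I\}\cup\{\supp(uM)\cup t^+ : u,t\in\Ft^r,\ u\cdot t=1\},\\
\cZ_n&=\{\supp(z)\cup(Mz)^- : z\in\Ft^n\}.
\end{align*}
Every member of $\cX_n$ meets every member of $\cZ_n$. Indeed, if $t\neq Mz$, then $t^+$ meets $(Mz)^-$. If $t=Mz$, then $(uM)\cdot z=u\cdot t=1$, so the supports meet. The set $I$ meets every member of $\cZ_n$, since these are nonempty.

A monotone circuit is a \emph{separator} if it accepts every member of $\cX_n$ and rejects every set that is disjoint from some member of $\cZ_n$.

\begin{corollary}\label{cor:separator}
Every separator has $2^{\Omega(n)}$ gates.
\end{corollary}
\begin{proof}
Let $v_1,\dots,v_n$ be the columns of $M$, and let $Z\subseteq[n]$ be $\eta$-biased. Write $\mathcal E_i$ for the event that $v_i$ is outside the span of $\{v_j:j\in Z\setminus\{i\}\}$. The columns $v_i$ with $i\in Z$ for which $\mathcal E_i$ holds are linearly independent, so there are at most $r$ of them. Since $\mathcal E_i$ is independent of the event $i\in Z$, we get $\sum_i\eta\Pr[\mathcal E_i]\leq r\leq\eta n/2$. Choose $i_0$ with $\Pr[\mathcal E_{i_0}]\leq1/2$, and put $t=v_{i_0}$.

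In a separator, set the inputs in $t^+\cup\{i_0\}$ to $1$ and those in $t^-$ to $0$. This leaves a circuit on subsets of $J=[n]\setminus\{i_0\}$. Choose $u$ uniformly subject to $u\cdot t=1$. The set $X=\supp(uM)\cap J$ is always accepted. It is $(\lfloor\kappa n\rfloor-1)$-wise uniform, because any that many columns indexed by $J$ are independent together with $t$.

If $\mathcal E_{i_0}$ fails, then $t=Mz$ for some $z$ supported in $Z\cap J$. The set $(J\setminus Z)\cup\{i_0\}\cup t^+$ is then disjoint from $\supp(z)\cup t^-\in\cZ_n$, so $J\setminus Z$ is rejected. Now apply Theorem~\ref{thm:circuit}.
\end{proof}

Since $M$ is sparse, each of $\cX_n$ and $\cZ_n$ is the range of a Boolean circuit of size $O(n)$ with output gates $o_i$, for $i\in I$. For $\cX_n$, the circuit outputs $I$ when $u\cdot t=0$. We assume that each non-input gate computes a binary Boolean function of two distinct earlier gates.

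Given such a circuit, take atoms $x_g^0,x_g^1$ for each gate $g$. For an input gate, put $D_g=\hat x_g^0\vee\hat x_g^1$. If $g$ has predecessors $h$ and $h'$, put
\[
D_g=\bigwedge_{a,b\in\{0,1\}}\bigl(\hat x_h^a*\hat x_{h'}^b\to\hat x_h^a*\hat x_{h'}^b*\hat x_g^{\,g(a,b)}\bigr).
\]
For further atoms $\vec q=(q_i)_{i\in I}$, define
\[
\Hit(\vec q\,)=\Bigl(\bigast_g D_g\to\bigvee_{i\in I}(q_i*x^1_{o_i})\Bigr)\wedge1 .
\]

\begin{definition}
Let $A_n$ be $\Hit(\vec q\,)$ for the circuit of $\cX_n$. Let $B_n$ be $\Hit(\vec p\,)$ for the circuit of $\cZ_n$, written with different atoms. Put
\[
K_n=\bigast_{i\in I}(\hat p_i\vee\hat q_i),\qquad \Phi_n=K_n\to A_n\vee B_n .
\]
\end{definition}

The form of $\Phi_n$ is due to Hrube\v{s} \cite{Hrubes}, and the use of $x\wedge 1$ is due to Jalali \cite{Jalali}. Clearly $|\Phi_n|=O(n)$.

\begin{lemma}\label{lem:provable}
$\FLe$ proves $\Phi_n$.
\end{lemma}
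\begin{proof}
A formula $\hat x$ can be added to any antecedent, by the rules for $1$ and $\wedge$. By the rules for $\to$, $*$ and $\vee$, it suffices to prove
\[
\{\hat p_i\}_{i\in P},\ \{\hat q_i\}_{i\in Q}\Rightarrow A_n\vee B_n
\]
for each partition $(P,Q)$ of $I$. If $Q$ is disjoint from some $X\in\cX_n$, then $P\supseteq X$, so $P$ meets every member of $\cZ_n$. By symmetry, we may therefore assume that $Q$ meets every member of $\cX_n$, and prove $A_n$.

The conjunct $1$ is immediate. For the other conjunct, move the formulas $D_g$ to the antecedent and split into cases on the input gates. Go through the other gates in order, each time using the conjunct of $D_g$ that matches the values of its predecessors. This leaves one formula $\hat x^a_g$ for each gate $g$, where $a$ is its value. Some $i\in Q$ has output $1$. Use $\hat q_i$ and $\hat x^1_{o_i}$ to prove the disjunction, and discard the rest.
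\end{proof}

\begin{lemma}\label{lem:false}
Suppose $Q\subseteq I$ is disjoint from a member of $\cX_n$, and let $q_i$ be true exactly for $i\in Q$. Then the gate atoms of $A_n$ have an assignment that makes $A_n$ false. If true is replaced by $\vm$ and false by $\vf$, then $A_n$ has value $\vf$ in $\RM$. The same holds for $B_n$ and $\cZ_n$.
\end{lemma}
\begin{proof}
Run the circuit on an input that produces this member, and make $x^a_g$ true exactly when $g$ has value $a$. Every $D_g$ is true and every $q_i*x^1_{o_i}$ is false. In $\RM$, every $D_g$ has value $\vm$: for a non-input gate, one conjunct is $\vm\to\vm$, and the others have antecedent $\vf$ and value $\vt$. So $A_n$ has value $(\vm\to\vf)\wedge\vm=\vf$.
\end{proof}

\section{Structural Calculi}\label{sec:structural}

In this section we prove Theorem~\ref{thm:main}. Fix $G$ and $\alpha$ as in the theorem, and drop the index $n$ from $\Phi,K,A,B$. Let $\pi$ be a $G$-proof of $\alpha\vee\Phi$. By Lemma~\ref{lem:cases}, we may fix one of the three cases: intuitionistic, relevant or affine. We shall turn $\pi$ into a separator.

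\subsection{Horn Closure}

The \emph{defining sequents} of a signed formula $s$ are
\begin{itemize}
\item $\bar s,s_1,\dots,s_m$, if $s$ is a product;
\item $\bar s,s_i$ for each component $s_i$, if $s$ is a sum;
\item $s,\F E$, if $s=\T{!E}$.
\end{itemize}
All of them are provable in $\ILL$. Let $\cD$ consist of the sequents of $\pi$, together with the defining sequents of $\T E$ and $\F E$ for every formula $E$ that is a member of a sequent of $\pi$ or a subformula of $\Phi$. The total number of members of the sequents in $\cD$ is $L=O(l(\pi)+n)$.

A set $C$ of signed formulas is \emph{closed} if
\[
(\Gamma,s)\in\cD\ \text{ and }\ \Gamma\subseteq C\quad\text{imply}\quad\bar s\in C .
\]
Here and below, $\Gamma\subseteq C$ means that every member of $\Gamma$ is in $C$.

Call a valuation in $\RM$ \emph{admissible} if the atoms of $\alpha$ have value $\vm$, the atoms of $\Phi$ have values in $\{\vf,\vm\}$, and $K$ has value $\vm$. Define a set $S_0$ as follows.
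\begin{itemize}
\item In the intuitionistic case, $S_0$ is the set of all $\F$-formulas.
\item In the relevant case, $S_0$ is the set of signed formulas that are designated under every admissible valuation.
\item In the affine case, $S_0$ is empty.
\end{itemize}
For $P,Q\subseteq I$ with $P\cup Q=I$, let $C(P,Q)$ be the least closed set that contains
\[
S_0\cup\{\T p_i,\T\hat p_i:i\in P\}\cup\{\T q_i,\T\hat q_i:i\in Q\}.
\]
By the defining sequents, $C(P,Q)$ contains $\T1$, each $\T(\hat p_i\vee\hat q_i)$, and $\T K'$ for each product $K'$ occurring in $K$, including $K$ itself.

\begin{lemma}\label{lem:sound}
Let $C=C(P,Q)$.
\begin{enumerate}
\item[(i)] If $\T A\in C$, then $Q$ meets every member of $\cX_n$. If $\T B\in C$, then $P$ meets every member of $\cZ_n$.
\item[(ii)] In the intuitionistic and affine cases, $\T\alpha\notin C$.
\item[(iii)] In the affine case, no sequent of $\pi$ is contained in $C$.
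\end{enumerate}
\end{lemma}
\begin{proof}
Consider first the relevant case. Under any valuation, the designated signed formulas form a closed set. Indeed, if $\Gamma,s$ is valid and $\Gamma$ is designated, then $s$ does not have value $\vt$, so $\bar s$ is designated; and the sequents in $\cD$ are valid by Lemma~\ref{lem:rm}.

Suppose $Q$ is disjoint from a member of $\cX_n$. Extend the valuation of Lemma~\ref{lem:false} by giving the value $\vm$ to all the other atoms. It is admissible, and it designates all the generators of $C$. Hence it designates all of $C$. It does not designate $\T A$, so $\T A\notin C$. The claim for $B$ is symmetric.

In the other two cases, consider $G$-derivations from the hypotheses $\F p_i$ for $i\in P$ and $\F q_i$ for $i\in Q$. In the affine case, the one-element sequent $\bar s$ is derivable for every $s\in C$. This is clear for the generators, and each closure step is a series of cuts. In the intuitionistic case, the same holds for every $\T$-formula $s\in C$. The reason is that a closure step producing a $\T$-formula uses only $\T$-formulas, as the sequents in $\cD$ have at most one $\F$-formula.

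Now (i) follows from Lemma~\ref{lem:false} and soundness for truth tables. For (ii), substitute $1$ for the atoms of $\Phi$. This makes the hypotheses provable and leaves $\alpha$ unchanged, so $\T\alpha\in C$ would give $G\vdash\alpha$. For (iii), a sequent of $\pi$ contained in $C$ would give, by cuts, a derivation of the empty sequent from satisfiable hypotheses.
\end{proof}

The next two subsections show that $C(P,Q)$ always contains $\T A$ or $\T B$.

\subsection{Pruning}

Let $C$ be a closed set. A formula $E$ is \emph{neutral} if both $\T E$ and $\F E$ are in $C$. A signed formula is neutral if its underlying formula is. By closure, if a sequent in $\cD$ is contained in $C$, then all its members are neutral.

\begin{definition}
We define the \emph{pruning} $E^\bullet$ of a neutral formula $E$ by recursion. Write $E^\bot$ for $E^\bullet$ if $E$ is neutral, and for $\bot$ otherwise. Define $E^\top$ in the same way with $\top$. Atoms and constants are unchanged, and
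\[
(E_1\vee E_2)^\bullet=E_1^\bot\vee E_2^\bot,\qquad
(E_1\wedge E_2)^\bullet=E_1^\top\wedge E_2^\top,\qquad
(!E)^\bullet={!(E^\top)} .
\]
If $E_1$ and $E_2$ are both neutral, put $(E_1*E_2)^\bullet=E_1^\bullet*E_2^\bullet$ and $(E_1\to E_2)^\bullet=E_1^\bullet\to E_2^\bullet$. Otherwise, put $(E_1*E_2)^\bullet=\bot$ and $(E_1\to E_2)^\bullet=\top$. Pruning keeps signs, and acts on a sequent member by member.
\end{definition}

\begin{lemma}[Pruning]\label{lem:prune}
If a sequent of $\pi$ is contained in $C$, then its pruning is provable in $G$.
\end{lemma}
\begin{proof}
We use induction on $\pi$. The induction hypothesis applies to every premise that is contained in $C$. An identity axiom prunes to an identity axiom. For the logical rules, let $s$ be the principal formula.

\emph{Cut.} The premises are $\Gamma,t$ and $\Delta,\bar t$, with $\Gamma,\Delta\subseteq C$. Closure gives $\bar t,t\in C$. So both premises are contained in $C$, and we cut their prunings.

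\emph{Product.} If all components of $s$ are neutral, the premise is contained in $C$, and we apply the same rule. Otherwise $s^\bullet$ is $\T\bot$ or $\F\top$, and the pruned conclusion is an axiom.

\emph{Dual product.} Closure under the premises $\Gamma_i,s_i$ gives $\bar s_i\in C$ for all $i$. So the defining sequent $s,\bar s_1,\dots,\bar s_m$ of $\bar s$ is contained in $C$, and all the $s_i$ are neutral. Hence the premises are contained in $C$, and we apply the same rule.

\emph{Sum.} If $s_i$ is neutral, its premise is contained in $C$. If not, the corresponding component of $s^\bullet$ is $\T\bot$ or $\F\top$, and the premise that we need is an axiom.

\emph{Dual sum and $(L!)$.} Let $t$ be the active formula of the premise. The sequent $s,\bar t$ is in $\cD$, so $t\in C$. The premise is therefore contained in $C$, the formula $t$ is neutral, and we apply the same rule.

\emph{Rule $(R!)$}, with $s=\F{!E}$. The pruned context still consists of formulas of the form $\T{!E'}$. If $E$ is neutral, apply $(R!)$ to the pruned premise. Otherwise apply it to the axiom for $\F\top$.

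\emph{Rules $(W!)$, $(C!)$ and structural rules}, including right weakening. Every member of a premise is a member of the conclusion. So all premises are contained in $C$, and the pruned inference is an instance of the same rule.

Signs are preserved throughout, so the construction respects the restriction to one conclusion when $G$ is intuitionistic.
\end{proof}

\begin{lemma}\label{lem:case12}
In the intuitionistic and relevant cases, $C(P,Q)$ contains $\T A$ or $\T B$.
\end{lemma}
\begin{proof}
Put $C=C(P,Q)$, and suppose that it contains neither. We first note that $S_0$ contains $\F(\alpha\vee\Phi)$, $\F(A\vee B)$, and $\F E$ for every subformula $E$ of $K$. In the intuitionistic case this is trivial. In the relevant case, take an admissible valuation. Every subformula of $\alpha$ has value $\vm$, because $\{\vm\}$ is closed under the operations of $\Lu$. The subformulas of $K$ have values at most $\vm$. So do $A$ and $B$, because of their conjunct $1$, and hence so does $\Phi$, whose antecedent has value $\vm$. This proves the claim. It also shows that, in the relevant case, all subformulas of $\alpha$ are neutral.

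The last sequent of $\pi$ is thus contained in $C$. By Lemma~\ref{lem:prune}, $G$ proves $\alpha^\bot\vee\Phi^\bot$. In the relevant case $\alpha^\bot=\alpha$. In the intuitionistic case $\alpha^\bot=\bot$, by Lemma~\ref{lem:sound}(ii).

Substitute $1$ for the atoms of $\Phi$. We show that $\Phi^\bot$ becomes equivalent to $\bot$. This is trivial unless $\Phi$ is neutral, so assume that it is. Since $\T\Phi,\T K\in C$, the defining sequent of $\F\Phi$ gives $\T(A\vee B)\in C$. Hence $K$ and $A\vee B$ are neutral, while $A$ and $B$ are not. Therefore
\[
\Phi^\bullet=K^\bullet\to\bot\vee\bot .
\]
All the factors $\hat p_i\vee\hat q_i$ and all the products in $K$ are neutral, and each factor has a neutral disjunct. A neutral disjunct prunes to $x\wedge1$ for an atom $x$, or to $\top\wedge1$. So $K^\bullet$ becomes equivalent to $1$, and $\Phi^\bullet$ to $\bot$.

It follows that $G$ proves $\alpha$, a contradiction.
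\end{proof}

\subsection{Slashing}

\begin{lemma}\label{lem:case3}
In the affine case, $C(P,Q)$ contains $\T A$ or $\T B$.
\end{lemma}
\begin{proof}
Put $C=C(P,Q)$. We define a set $R\subseteq C$ by recursion on formulas. A signed formula $s\in C$ is in $R$ if it satisfies the following \emph{side condition}.
\begin{itemize}
\item For a product or a dual sum: all components are in $R$.
\item For a sum: some component is in $R$.
\item For a dual product with two components: $\bar s_1\in R$ implies $s_2\in R$, and $\bar s_2\in R$ implies $s_1\in R$.
\item For $\T{!E}$: $\T E\in R$.
\end{itemize}
There is no side condition for the remaining signed formulas, in particular for $\F{!E}$.

We claim that if $\Gamma,t$ is a sequent of $\pi$ and $\Gamma\subseteq R$, then $\bar t\in R$. Closure gives $\bar t\in C$, so only the side condition has to be checked. We use induction on $\pi$. Call a premise \emph{good} if it consists of the occurrence $t$ and of members of $R$. If there is a good premise, the induction hypothesis gives the claim.

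\emph{Identity.} Here $\bar t$ is the member of $\Gamma$.

\emph{Cut.} Say $t$ comes from the premise with cut formula $s$. The induction hypothesis for the other premise gives $s\in R$. So the first premise is good.

\emph{A rule for a product, a sum or a dual of one, with $t$ principal.} For a dual product or a sum, the induction hypothesis gives $\bar t_i\in R$ for all $i$. For a dual sum, it gives $\bar t_i\in R$ for some $i$. For a binary product, it shows that $t_1\in R$ implies $\bar t_2\in R$, and that $t_2\in R$ implies $\bar t_1\in R$. In each case this is the side condition of $\bar t$. For a product without components, $\bar t$ has no side condition.

\emph{The same rules, with $t$ not principal.} The principal formula $s$ is in $R$. If it is a product, a sum or a dual sum, its side condition provides a good premise. If it is a dual product, say $t$ comes from the first premise. The induction hypothesis for the second premise gives $\bar s_2\in R$. Hence $s_1\in R$, and the first premise is good.

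\emph{Exponential rules.} If $t$ has the form $\T{!E}$, then $\bar t$ has no side condition. Otherwise, in $(L!)$, $(W!)$ and $(C!)$ the premise is good. In $(R!)$ we have $t=\F{!E}$, and the induction hypothesis gives $\T E\in R$.

\emph{Structural rules.} If $t$ is in the shared context, every premise is good. If $t$ is in $\Sigma_i$, choose $j$ with $e_{ji}\leq1$. If $e_{ji}=0$, then the $j$th premise is contained in $R$, contrary to Lemma~\ref{lem:sound}(iii). So $e_{ji}=1$, and the $j$th premise is good.

This proves the claim. For the last sequent of $\pi$, it gives $\T(\alpha\vee\Phi)\in R$. By Lemma~\ref{lem:sound}(ii), $\T\Phi\in R$. Next, $R$ contains $\T1$, the formulas $\T p_i,\T\hat p_i$ for $i\in P$, and $\T q_i,\T\hat q_i$ for $i\in Q$. Building up $K$ from these, we get $\T K\in R$. The side condition of $\T\Phi$ now gives $\T(A\vee B)\in R$. So $\T A$ or $\T B$ is in $R\subseteq C$.
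\end{proof}

\subsection{Interpolation and Separation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The formulas $\Phi_n$ are $\FLe$-provable by Lemma~\ref{lem:provable}. For the lower bound, let $f(P)=1$ if and only if $\T B\in C(P,I)$. The closure is generated by at most $L$ Horn rules, each with at most $L$ premises, and it is reached in at most $L$ rounds. The members of $S_0$ are constants, and each other generator is either a constant or an input bit. So $f$ has a monotone circuit with $O(L^3)$ gates.

If $P$ is disjoint from a member of $\cZ_n$, then $f(P)=0$ by Lemma~\ref{lem:sound}(i). If $P\in\cX_n$, the same lemma gives $\T A\notin C(P,I\setminus P)$. By Lemmas~\ref{lem:case12} and~\ref{lem:case3},
\[
\T B\in C(P,I\setminus P)\subseteq C(P,I),
\]
so $f(P)=1$. The circuit is therefore a separator, and Corollary~\ref{cor:separator} gives $(l(\pi)+n)^3\geq2^{\Omega(n)}$. None of the constants depends on $G$ or $\alpha$.
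\end{proof}

\begin{remark}
The rules of a standard Frege system for the logic of $G$ are derivable in $G$. So a Frege proof with $\ell$ lines gives a $G$-proof with $O(\ell)$ lines. Extension variables can be substituted away with only a linear increase in the number of lines. Hence the bound $2^{\Omega(n)}$ holds for Frege and extended Frege systems too. It also holds for $\Phi_n$ itself: take a fresh atom for $\alpha$.
\end{remark}

\begin{corollary}\label{cor:order}
Let $G$ and $H$ be structural calculi, where $G$ has finitely many structural rules and $H$ is proper. Then $G\leq_{\FLe}H$ if and only if $H$ proves every $\Lu$-theorem of $G$.
\end{corollary}
\begin{proof}
If $G$ proves $\alpha\in\Lu$ and $H$ does not, then $\alpha\vee\Phi_n$ has $G$-proofs of size $O(n)$ and Theorem~\ref{thm:main} applies to $H$.

Conversely, suppose $H$ proves all $\Lu$-theorems of $G$. If $G$ is classical, so is $H$, since $\LJ_!$ does not prove $\neg\neg p\to p$. A structural rule $(e_{ji})$ is equivalent to the axiom
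\[
p_1*\dots*p_k\to\bigvee_j p_1^{e_{j1}}*\dots*p_k^{e_{jk}},
\]
and right weakening is equivalent to $0\to p$. The calculus $H$ proves the finitely many such axioms of $G$. Substitute for $p_i$ the product of $\Sigma_i$, with its $\F$-formulas negated. Then cuts simulate each structural inference of $G$ in polynomial size.
\end{proof}

\section{Cut-free Calculi}\label{sec:cut}

We now turn to the cut rule, using a linear version of the Tseitin formulas \cite{Tseitin}. Take simple connected $3$-regular expander graphs with $n$ vertices, and give each vertex $v$ a charge $\gamma_v\in\Ft$, with total charge $1$. There is a variable $\xi_e$ for each edge $e$. The Tseitin formula has four clauses for each vertex $v$, saying that the variables at $v$ sum to $\gamma_v$. Its resolution refutations have $2^{\Omega(n)}$ clauses \cite{Urq,BW}.

Let $U$ be the product of the formulas $\hat x_e^0\vee\hat x_e^1$, bracketed along a balanced binary tree. For each vertex $v$, fix an order $e,f,g$ of its edges, and form the \emph{terms} $x_e^a*(x_f^b*x_g^c)$ with $a+b+c\neq\gamma_v$. Let $V$ be the disjunction of all terms, and put $\Psi_n=U\to V$. This formula has size $O(n)$.

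\begin{theorem}\label{thm:cut}
The formulas $\Psi_n$ have $\FLe$-proofs of size $n^{O(1)}$, while their cut-free $\LK_!$-proofs have $2^{\Omega(n)}$ lines.
\end{theorem}
\begin{proof}
\emph{Upper bound.} Let $\lambda$ be a linear map from edge assignments to $\Ft^3$, and let $\tau$ be a node of the tree. For each value $y$ that $\lambda$ takes on assignments supported below $\tau$, we define a formula $[\tau,\lambda,y]$. At a leaf $e$, it is the disjunction of those $\hat x_e^a$ for which $\xi_e=a$ gives the value $y$. At a node with children $\tau_0,\tau_1$, it is the disjunction of all defined formulas $[\tau_0,\lambda,y_0]*[\tau_1,\lambda,y_1]$ with $y_0+y_1=y$. The tree has logarithmic depth, so these formulas have polynomial size.

For each linear map $\varphi:\Ft^3\to\Ft^3$, there are polynomial-size $\FLe$-proofs of
\begin{equation}\label{eq:refine}
[\tau,\varphi\lambda,y']\ \Leftrightarrow\bigvee_{\varphi(y)=y'}[\tau,\lambda,y].
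\end{equation}
This follows by induction on $\tau$, using that $*$ distributes over $\vee$. Each node needs a constant number of inferences.

For a nonempty vertex set $S$, let $\sigma_S$ be the sum over $v\in S$ of the variables at $v$, and let $\gamma_S$ be the charge of $S$. Put
\[
\Bad_S=[\text{root},(\sigma_S,0,0),(\gamma_S+1,0,0)].
\]
If $S$ is a proper subset, this is defined because the graph is connected. If $S$ contains all vertices, then $\sigma_S=0$ and $\gamma_S=1$, so $\Bad_S=U$.

For $v\notin S$, apply \eqref{eq:refine} to $\lambda=(\sigma_S,\sigma_{\{v\}},0)$. This gives short proofs of $\Bad_{S\cup\{v\}}\Rightarrow\Bad_S\vee\Bad_{\{v\}}$. Next apply \eqref{eq:refine} to $\lambda=(\xi_e,\xi_f,\xi_g)$, for the edges at $v$. It shows that $\Bad_{\{v\}}$ implies a disjunction of the formulas $[\text{root},\lambda,(a,b,c)]$ with $a+b+c\neq\gamma_v$. Each of these is a product of $\hat x^a_e$, $\hat x^b_f$, $\hat x^c_g$ and of factors of $U$. The latter imply $1$, so $\Bad_{\{v\}}\Rightarrow V$ has a short proof. Adding the vertices one at a time gives $U\Rightarrow V$.

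\emph{Lower bound.} We adapt the usual simulation of cut-free proofs by resolution. Delete unused sequents from a cut-free proof. Apart from $\F\Psi_n$, it then contains only $\T$-signed subformulas of $U$ and $\F$-signed subformulas of $V$. Assign literals to some of them:
\[
\T x_e^a,\ \T\hat x_e^a\mapsto(\xi_e\neq a),\qquad
\F x_e^a\mapsto(\xi_e=a),\qquad
\F(x_f^b*x_g^c)\mapsto(\xi_e\neq a).
\]
In the last case, $x_e^a*(x_f^b*x_g^c)$ is the term that contains this subformula. It is unique because the graph is simple. Map each sequent to the clause of the literals of its members.

The only axioms are identities on atoms, and they become clauses $\xi\vee\neg\xi$. For a unary rule, the clause of the conclusion contains that of the premise. Introducing $\T(\hat x^0_e\vee\hat x^1_e)$, or a whole term on the right, becomes a resolution on $\xi_e$. Introducing $\F(x_f^b*x_g^c)$ becomes two resolutions with the Tseitin clause $(\xi_e\neq a)\vee(\xi_f\neq b)\vee(\xi_g\neq c)$. The last sequent becomes the empty clause. Weakenings and tautological axioms can be removed from a resolution refutation without lengthening it, so the bound follows.
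\end{proof}

\begin{corollary}\label{cor:table}
Let $G$ be the cut-free version of $\FLe$, $\mathbf{IMALL}$, $\ILL$, $\CFL$, $\mathbf{MALL}$ or $\LL$, and let $X,Y\subseteq\{c,w,cut\}$. If $X\not\subseteq Y$, there are $\FLe$-provable formulas of size $O(n)$ that have polynomial-size proofs in $GX$ and need $2^{\Omega(n)}$ lines in $GY$. Hence $GX\leq_{\FLe}GY$ if and only if $X\subseteq Y$.
\end{corollary}
\begin{proof}
Suppose $c\in X\setminus Y$. Then $GY$ is a subsystem of $\LLW$. The formula $p\to p*p$ has a cut-free proof with one contraction. It is not provable in $\LLW$, since it fails in the three-element \L ukasiewicz algebra, where $!$ sends every value below $1$ to $0$. Apply Theorem~\ref{thm:main}.

Suppose $w\in X\setminus Y$. Then $GY$ is a subsystem of $\LLC$. The formula $p\to1$ has a cut-free proof with one weakening, and it fails in $\RM$ at $p=\vt$. Apply Theorem~\ref{thm:main} again.

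Finally, if $cut\in X\setminus Y$, apply Theorem~\ref{thm:cut}.
\end{proof}

\section{Conclusion and Future Work}

Among proper structural calculi with finitely many rules, efficiency on the theorems of $\FLe$ is determined by provability. Either one calculus simulates the other, or there is a gap of the largest possible order.

Our results do not give a lower bound for $\LK$. With both weakening and contraction, pruning has no three-valued model to keep the Horn closure sound, and slashing may have no good premise. We also have no lower bound for Frege systems with the substitution rule. Another question is whether Theorem~\ref{thm:main} extends to all structural rules without a shared context, apart from the sets of rules that give classical logic.

\section{Detailed Proofs}\label{sec:details}

It remains to prove Theorem~\ref{thm:circuit}.

\subsection{Reduction to Sparse Sets}

Choose an integer $m$ so large that the number $\beta$ defined by $(1-\beta)^m=1/2$ satisfies
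\[
\rho:=\sqrt{\beta/(1-\beta)}\leq3^{-162}.
\]
Put $\eta=\beta^m$ and $d=\lfloor k/18\rfloor\geq2$. Replace each input of the circuit by the disjunction of a block of $m$ new inputs. This adds fewer than $mN$ gates.

Given $X$, leave the blocks indexed outside $X$ empty. In each other block, independently choose a $\beta$-biased set conditioned on being nonempty. Any $k$ membership bits of the resulting set are independent and $\beta$-biased, and the new circuit always accepts it. On the other side, a $\beta$-biased set of new inputs contains each whole block independently with probability $\eta$. So its complement is rejected with probability at least $1/2$.

From now on, $X$ and $Z$ denote these two new random sets, and $N$ is the new number of inputs. We show that the new circuit has more than $3^d/8$ gates. Put
\[
\delta=3^{-d}\leq1/9,\qquad\varepsilon=\delta^{40},\qquad\text{so that}\quad\rho^d\leq\delta^{162}.
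\]

\subsection{A Measure on Pairs of Events}

For real functions on $\{0,1\}^N$, let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and the $L^2$ norm of the uniform distribution. We write $W$ for a point of the cube and $\E$ for expectation over $X$ or $Z$.

Put $\lambda=(1/2-\beta)/(1-\beta)$, which lies in $[1/3,1/2]$. Under the product distribution $\mu_X$, we have $W_i=1$ for $i\in X$, and each other coordinate is $1$ with probability $\lambda$. Under $\nu_Z$, we have $W_i=0$ for $i\in Z$, and each other coordinate is $0$ with probability $\lambda$. Write $\mu_X(h)$ and $\nu_Z(h)$ for the means of $h$, and put $\|h\|_X=\mu_X(h^2)^{1/2}$.

The mean $\mu_X(2W_i-1)$ is $1$ if $i\in X$ and $-\beta/(1-\beta)$ otherwise. As a function of $X$, it has expectation $0$ and variance $\rho^2$. Since $X$ is $18d$-wise independent, every $h$ of degree at most $9d$, with Fourier coefficients $\widehat h(S)$, satisfies
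\begin{equation}\label{eq:noise}
\E\,\mu_X(h)=\langle h,1\rangle,\qquad\E\,\mu_X(h)^2=\sum_S\rho^{2|S|}\,\widehat h(S)^2 .
\end{equation}
The same identities hold for $\nu_Z$, with no restriction on the degree.

We use hypercontractivity in the following form \cite[Theorem 10.21]{OD}. Consider a product distribution in which each coordinate is constant or takes both values with probability at least $1/3$. Then the $L^4$ norm of a polynomial $h$ is at most $3^{\deg h}$ times its $L^2$ norm. By Cauchy--Schwarz,
\begin{equation}\label{eq:hyper}
\|hh'\|\leq3^{\deg h+\deg h'}\|h\|\,\|h'\|.
\end{equation}
Squaring three times, we get for $\deg h\leq d$
\begin{equation}\label{eq:powers}
\|h^2\|\leq\delta^{-2}\|h\|^2,\qquad\|h^4\|\leq\delta^{-8}\|h\|^4,\qquad\|h^8\|\leq\delta^{-24}\|h\|^8 .
\end{equation}
These inequalities also hold for the $L^2$ norms of $\mu_X$ and $\nu_Z$.

For a set $\cA$ of values of $X$, let $a_\cA$ be the polynomial of degree at most $d$ with $\langle a_\cA,h\rangle=\E[\one_\cA\,\mu_X(h)]$ for all $h$ of degree at most $d$. It is additive over disjoint unions, and it is $1$ when $\cA$ contains all values. Apply Cauchy--Schwarz and \eqref{eq:noise}, first to $a_\cA$ and then to the part of $h$ of degree above $d$. This gives $\|a_\cA\|\leq\Pr[\cA]^{1/2}$ and
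\begin{equation}\label{eq:a}
\bigl|\langle a_\cA,h\rangle-\E[\one_\cA\,\mu_X(h)]\bigr|\leq\rho^d\|h\|\qquad(\deg h\leq9d).
\end{equation}

For a set $\cB$ of values of $Z$, define $b_\cB$ by $\langle b_\cB,h\rangle=\E[\one_\cB\,\nu_Z(h)]$ for all $h$. If $W$ is drawn from $\nu_Z$ for a random $Z$, then $W$ is uniform and $b_\cB(W)=\Pr[Z\in\cB\mid W]$. So $0\leq b_\cB\leq1$. Taking for $h$ the part of $b_\cB$ of degree above $d$, and using \eqref{eq:noise} for $\nu_Z$, we obtain
\begin{equation}\label{eq:b}
\|b_\cB-b_\cB^{\leq d}\|\leq\rho^d .
\end{equation}

Now define
\[
\omega(\cA,\cB)=\max_{\cA'\subseteq\cA}\bigl\|a_{\cA'}\sqrt{b_\cB}\bigr\| .
\]
This quantity is monotone in each argument. It is also subadditive under unions in each argument. For the first argument, split $\cA'$ into two disjoint parts. For the second, use $b_{\cB_1\cup\cB_2}\leq b_{\cB_1}+b_{\cB_2}$.

\begin{lemma}\label{lem:clean}
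Suppose $\omega(\cA,\cB)\leq2\varepsilon$. By removing a set of probability at most $\delta$ from each of $\cA$ and $\cB$, we can obtain $\cA^*$ and $\cB^*$ with $\omega(\cA^*,\cB^*)\leq\varepsilon$.
\end{lemma}
\begin{proof}
Put $b=b_\cB$ and $h=b^{\leq d}$, so that $\|h\|\leq1$. We arrange that $h$ is very small under $\mu_X$ for $X\in\cA^*$, and rarely small under $\nu_Z$ for $Z\in\cB^*$.

Since $b\leq\sqrt b$, we have $\|a_\cA b\|\leq2\varepsilon$. By \eqref{eq:hyper}, \eqref{eq:a} and \eqref{eq:b},
\begin{align*}
\E[\one_\cA\|h\|_X^2]
&\leq\langle a_\cA,h^2\rangle+\rho^d\|h^2\|\\
&=\langle a_\cA b,h\rangle+\langle a_\cA h,h-b\rangle+\rho^d\|h^2\|
\leq2\varepsilon+2\delta^{-2}\rho^d\leq3\varepsilon .
\end{align*}
Let $\cA^*=\{X\in\cA:\|h\|_X^2\leq3\delta^{39}\}$. By Markov's inequality, we have removed probability at most $\delta$.

Let $\chi$ be the indicator function of $\{W:|h(W)|<\delta^6\}$. On this set, $b\leq\delta^6+|b-h|$. Hence
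\[
\E[\one_\cB\,\nu_Z(\chi)]=\langle b,\chi\rangle\leq\delta^6+\rho^d\leq2\delta^6 .
\]
Let $\cB^*=\{Z\in\cB:\nu_Z(\chi)\leq2\delta^5\}$. Again we have removed probability at most $\delta$.

Take any $\cA'\subseteq\cA^*$, and put $a=a_{\cA'}$. For $Z\in\cB^*$, Cauchy--Schwarz and \eqref{eq:powers} give
\[
\nu_Z(a^2\chi)\leq(2\delta^5)^{1/2}\,\delta^{-2}\,\nu_Z(a^2)\leq\tfrac12\nu_Z(a^2).
\]
So $\nu_Z(a^2)\leq2\nu_Z(a^2(1-\chi))\leq2\delta^{-48}\nu_Z(a^2h^8)$. Averaging over $Z$, we get
\begin{equation}\label{eq:step}
\bigl\|a\sqrt{b_{\cB^*}}\bigr\|^2\leq2\delta^{-48}\langle a,ah^8\rangle .
\end{equation}

The polynomial $ah^8$ has degree at most $9d$, and its norm is at most $\delta^{-33}$ by \eqref{eq:hyper} and \eqref{eq:powers}. For $X\in\cA'$ we have $\|h^8\|_X\leq\delta^{-24}(3\delta^{39})^4=81\delta^{132}$. Also $\E\|a\|_X^2=\|a\|^2\leq1$ by \eqref{eq:noise}. So \eqref{eq:a} gives
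\[
\langle a,ah^8\rangle\leq\E\bigl[\one_{\cA'}\|a\|_X\|h^8\|_X\bigr]+\rho^d\delta^{-33}\leq81\delta^{132}+\delta^{129}.
\]
The right side of \eqref{eq:step} is therefore at most $162\delta^{84}+2\delta^{81}\leq\delta^{80}=\varepsilon^2$.
\end{proof}

\subsection{Approximating the Gates}

We assign to each node $g$ of the circuit a pair $(\cA_g,\cB_g)$ with $\omega(\cA_g,\cB_g)\leq\varepsilon$.

For the constant $1$, let $\cA_g$ contain all values and let $\cB_g$ be empty. For the constant $0$, do the opposite. In both cases $\omega=0$.

For the input $i$, take $\cA_g=\{X:i\in X\}$ and $\cB_g=\{Z:i\in Z\}$. Then $b_{\cB_g}\leq1-W_i$. Let $a=a_{\cA'}$ with $\cA'\subseteq\cA_g$. For $X\in\cA'$, the function $a(1-W_i)$ vanishes on the support of $\mu_X$. So \eqref{eq:a} gives
\[
\bigl\|a\sqrt{b_{\cB_g}}\bigr\|^2\leq\langle a,a(1-W_i)\rangle\leq\rho^d\leq\varepsilon^2 .
\]

For a gate whose predecessors have pairs $(\cA_1,\cB_1)$ and $(\cA_2,\cB_2)$, form $(\cA_1\cup\cA_2,\cB_1\cap\cB_2)$ if it is a disjunction, and $(\cA_1\cap\cA_2,\cB_1\cup\cB_2)$ if it is a conjunction. In both cases $\omega\leq2\varepsilon$. Apply Lemma~\ref{lem:clean}, and call the removed values \emph{discarded}.

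By induction on $g$, the set $\cA_g$ contains every $X$ that $g$ accepts and that is never discarded. Likewise, $\cB_g$ contains every $Z$ whose complement $g$ rejects and that is never discarded.

Suppose the circuit has at most $1/(8\delta)=3^d/8$ gates. Then the pair $(\cA,\cB)$ of the output satisfies $\Pr[\cA]\geq7/8$ and $\Pr[\cB]\geq3/8$. The polynomial $1-a_\cA$ belongs to the complement of $\cA$, so its norm is at most $\sqrt{1/8}$. Therefore
\[
\omega(\cA,\cB)\geq\bigl\|\sqrt{b_\cB}\bigr\|-\|1-a_\cA\|\geq\sqrt{3/8}-\sqrt{1/8}>\tfrac14>\varepsilon .
\]
This contradiction proves Theorem~\ref{thm:circuit}.\qed

\end{document}
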